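# Multiplicative chaos for the two-dimensional Coulomb gas: Fisher–Hartwig asymptotics via cluster expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fisher–Hartwig asymptotics for the characteristic polynomial of the Coulomb gas on the sphere at all inverse temperatures $0<\beta<2+\varepsilon_0$. We deduce that its powers converge to Gaussian multiplicative chaos in the whole subcritical phase. To pass the determinantal point $\beta=2$, we regard the gas as a Jastrow–Slater state and extend the fermionic cluster expansion of Lauritsen and Seiringer to a Jastrow factor of infinite range.

**Contents.** 1. Introduction and main results. 2. Preliminary computations. 3. Fermionic cluster expansion. 4. Moments of the characteristic polynomial. 5. Higher temperatures.

## 1 Introduction and main results

We study $N$ equal charges on the unit sphere $\mathbb S^2\subset\mathbb R^3$ at inverse temperature $\beta>0$. Their law is
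$$\frac1{Z_{N,\beta}}\prod_{i<j}|x_i-x_j|^\beta\,dx_1\cdots dx_N ,\tag{1.1}$$
and $\mathbb E$ denotes its expectation. The centred logarithm of the modulus of the characteristic polynomial is
$$h_N(y)=-\sum_{j=1}^NL(y,x_j),\qquad L(x,y)=-\log|x-y|+\log2-\tfrac12 ,$$
where the constant gives $L$ mean zero. Our main result is the convergence
$$\frac{e^{\gamma h_N(y)}}{\mathbb E\,e^{\gamma h_N(y)}}\,dy\ \longrightarrow\ \text{Gaussian multiplicative chaos},\qquad 0<\gamma<2\sqrt\beta ,$$
for all $\beta$ up to a threshold strictly larger than $2$.

In the plane, the analogue of $h_N$ tested against smooth functions converges to a Gaussian free field. This was shown by Rider and Virág [RV] for $\beta=2$ and in [LeS, BBNY] for all $\beta$. Exponentiating the unsmoothed field requires more, namely joint moments of the characteristic polynomial up to factors $1+o(1)$. These *Fisher–Hartwig asymptotics* depend on the arrangement of the particles at the microscopic scale.

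On the circle, such asymptotics go back to Widom [Wi] for $\beta=2$. Convergence to chaos was proved there in [We, NSW], and for general $\beta$ by Lambert and Najnudel [LN]. These works use determinantal formulas or explicit recursions.

For two-dimensional Coulomb gases, the results known to us concern $\beta=2$. Webb and Wong [WW] treated one singularity for the Ginibre ensemble. Bourgade, Dubach, Hartung and Keles [BDHK] treated several singularities for normal matrix models and deduced convergence to chaos. For general $\beta$, Lambert, Leblé and Zeitouni [LLZ] found the leading order of the maximum of the field, while convergence of its exponential remained open. Recently, Boursier and Leblé [BL] proved exponential decay of correlations and existence of the infinite-volume limit in the plane for $\beta\le2$.

Our starting point is that (1.1) is the squared modulus of a Slater determinant times the Jastrow factor $\prod_{i<j}|x_i-x_j|^{\beta-2}$. Jancovici [Ja] computed the first order in $\beta-2$. Lauritsen and Seiringer [LS], making rigorous an expansion of Gaudin, Gillespie and Ripka [GGR], showed how to sum all orders for a Jastrow–Slater state. They group the particles into clusters using the Jastrow bonds, link the clusters by one-particle kernels, and bound the remaining determinant by a Gram inequality. Their criterion requires the Jastrow bond to have a small integral, whereas here this integral diverges with $N$. We overcome this with an exact identity that turns the long-range part of the bond into a field of finite range.

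### 1.1 Precise statement of results

**Theorem 1.1.** *There is an absolute constant $\varepsilon_0>0$ such that for every $0<\beta<2+\varepsilon_0$ there is a function $c_\beta:[0,\infty)\to(0,\infty)$ with the following property. Let $y_1,\dots,y_m\in\mathbb S^2$ be distinct, let $\gamma_1,\dots,\gamma_m\ge0$, and let $f$ be smooth and real with mean zero. Then, as $N\to\infty$,*
$$
\begin{aligned}
\mathbb E\Big[e^{\sum_jf(x_j)}\prod_{k=1}^me^{\gamma_kh_N(y_k)}\Big]
&=(1+o(1))\prod_{k=1}^mc_\beta(\gamma_k)\,N^{\gamma_k^2/(4\beta)}\\
&\quad\times\exp\Big(\frac1\beta\sum_{k<l}\gamma_k\gamma_lL(y_k,y_l)-\frac1\beta\sum_k\gamma_kf(y_k)+\frac1{4\pi\beta}\int|\nabla f|^2\Big).
\end{aligned}
$$

To state the second theorem we recall the limiting object.

**Definition 1.2.** Let $X$ be the centred Gaussian field on $\mathbb S^2$ with covariance $L$, and let $X^{(r)}$ be its convolution with a smooth radial mollifier of radius $r$. For $0<\kappa<2$, the measures $e^{\kappa X^{(r)}(y)}dy/\mathbb Ee^{\kappa X^{(r)}(y)}$ converge weakly in probability as $r\to0$. The limit $\mu^\kappa$ is non-zero and does not depend on the mollifier [Ka, Be]. It is the *Gaussian multiplicative chaos* with parameter $\kappa$.

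**Theorem 1.3.** *Let $0<\beta<2+\varepsilon_0$ and $0<\gamma<2\sqrt\beta$. Then $e^{\gamma h_N(y)}dy/\mathbb Ee^{\gamma h_N(y)}$ converges in law to $\mu^{\gamma/\sqrt\beta}$ for the weak topology of measures.*

To our knowledge both theorems are new for every $\beta\neq2$. The proof has three parts.

1. We prove a screening estimate, Proposition 2.3, which is uniform in weak external fields. For $\beta>2$ it comes from the cluster expansion.
2. We combine it with the conformal symmetry of the sphere to compute the exponential moments of smeared charges, with errors that are summable over all scales. Screening then decouples the microscopic neighbourhoods of the points $y_k$.
3. We deduce Theorem 1.3 by the truncated second moment method of [Be, LOS, CFLW].

**Remark 1.4 (Scope).** The range of $\gamma$ is the full subcritical range. The constant $\varepsilon_0$ is small and we do not compute it. We do not treat large $\beta$, or planar droplets, which have an edge.

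**Remark 1.5 (Off-diagonal order).** The one-particle density matrix of the bosonic state $\prod_{i<j\le N+1}|x_i-x_j|^{\beta/2}$, divided by its value on the diagonal, is $\mathbb Ee^{\beta(h_N(x)+h_N(y))/2}/\mathbb Ee^{\beta h_N(x)}$. By Theorem 1.1 this is asymptotic to a constant times $(\sqrt N|x-y|)^{-\beta/4}$. This is the exponent predicted by the argument of Girvin and MacDonald [GM].

Section 2 fixes the notation and states the screening estimate. Section 3 proves it for $\beta>2$. Section 4 derives both theorems from it. Section 5 proves the estimate for $\beta\le2$, where a positivity argument can replace the expansion.

## 2 Preliminary computations

**Notation 2.1.**

- We rescale $\mathbb S^2$ to the sphere $S$ of diameter $\sqrt N$, with $N$ large. The density is then $1/\pi$, and a chordal ball $B(x,r)\subset S$ has area $\pi r^2$. The field $h_N$ and Dirichlet integrals are unchanged, and $L(x,y)=\frac12\log N-\frac12-\log|x-y|$.
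- We write $\nu(f)=\sum_jf(x_j)$. Covariances and $(\nabla f)^2=\nabla f\cdot\nabla f$ are complex bilinear.
- The *chart centred at* $o\in S$ is the stereographic coordinate $z$ with $z(o)=0$ in which
$$dx=w^2\,d^2z,\qquad |x-x'|=|z-z'|\sqrt{ww'},\qquad w=(1+|z|^2/N)^{-1}.$$
- The *cells* $Q$ are the Voronoi cells of a maximal $\frac12$-separated set $\{x_Q\}$. They have diameter at most $1$ and boundedly many sides, and boundedly many of them meet any unit ball. We fix a smooth partition of unity $\eta_Q$, supported in $B(x_Q,1)$, with bounded gradients.
- Constants $C,c>0$ never depend on $N$. In Section 3 they do not depend on $\beta$ either. For operators, $\|\cdot\|_p$ is the Schatten norm and $\det_p$ is the regularized determinant [Si].

### 2.1 The Slater determinant

Represent the point $z$ by the unit vectors $\xi\in\mathbb C^2$ with $z=\sqrt N\xi_1/\xi_2$. With $\xi\wedge\xi'=\xi_1\xi_2'-\xi_2\xi_1'$ and $(\xi,\xi')=\xi_1\bar\xi_1'+\xi_2\bar\xi_2'$ we have
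$$|x-x'|=\sqrt N\,|\xi\wedge\xi'|,\qquad |(\xi,\xi')|^2=1-|x-x'|^2/N .$$
A function has *weight* $m$ if $f(e^{i\theta}\xi)=e^{im\theta}f(\xi)$. Its modulus is then a function on $S$, and we write $\mathcal H_m$ for the corresponding $L^2$ space. In a chart we evaluate such functions at $\xi=\sqrt w\,(z/\sqrt N,1)$.

The $SU(2)$-invariant vector field $D=N^{-1/2}(\xi_2\partial_{\bar\xi_1}-\xi_1\partial_{\bar\xi_2})$ raises the weight by $2$. Its adjoint is $D^*=-\bar D$. On weight $m$ one computes
$$[D,D^*]=m/N,\qquad D=w^{m/2-1}\,\bar\partial\,w^{-m/2}.\tag{2.1}$$
In particular $\int\nabla f\cdot\nabla g=4\int\bar Df\,Dg$ for functions on $S$, and
$$D_x\bar D_y\log|x-y|=0,\qquad D_x\bar D_x\log|x-y|=-\frac1{2N}\qquad(x\ne y).\tag{2.2}$$
Since $DD^*\ge2/N$ on $\mathcal H_2$, every smooth function of weight $2$ is of the form $Dg$. Hence any smooth $f,g$ on $S$ can be written, up to constants, as
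$$f=\sum_Qf_Q,\quad\bar Df_Q=\eta_Q\bar Df,\qquad\qquad g=\sum_Qg^Q,\quad Dg^Q=\eta_QDg.\tag{2.3}$$

The kernel of $D$ in $\mathcal H_{N-1}$ is the $N$-dimensional space of homogeneous polynomials in $\xi$ of degree $N-1$. Its Slater determinant is a multiple of $\Psi=\prod_{i<j}\xi^{(i)}\wedge\xi^{(j)}$. Thus $|\Psi|^2$ gives the law (1.1) at $\beta=2$ [Ca], whose expectation we denote by $\mathbb E^{\rm Sl}$. The projection $P$ onto this kernel, and an operator $G:\mathcal H_{N+1}\to\mathcal H_{N-1}$, are given by
$$P(\xi,\xi')=\frac{(\xi,\xi')^{N-1}}\pi,\qquad G(\xi,\xi')=\frac{(\xi,\xi')^N}{\pi\sqrt N\,\xi\wedge\xi'} .$$
From $\bar\partial(\pi z)^{-1}=\delta$ and (2.1) we get $DG=1$. Taking $\xi'=(0,1)$ and integrating over the phase of $\xi_1$ gives $PG=0$. Consequently $GD=1-P$, and the operators
$$\mathcal D=\begin{pmatrix}1&D^*\\D&0\end{pmatrix},\qquad\mathcal G=\begin{pmatrix}P&G\\G^*&-G^*G\end{pmatrix}$$
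on $\mathcal H_{N-1}\oplus\mathcal H_{N+1}$ are inverse to each other. By ellipticity $\mathcal G$ maps $L^2$ to $H^1$, so $\|\mathcal G\|_3<\infty$. At distance $d$ the kernels satisfy
$$|P|\le Ce^{-cd^2},\qquad|G|\le Cd^{-1}e^{-cd^2},\qquad|G^*G|\le C(1+|\log d|)e^{-cd^2}.\tag{2.4}$$

### 2.2 The screening estimate

For real $\psi$, let $\mathbb E_\psi$, $\operatorname{Cov}_\psi$ and $\rho_\psi$ be the expectation, covariance and one-particle density of (1.1) reweighted by $e^{\nu(\psi)}$.

**Definition 2.2.** A *local factor* of size $A$ on $Y\subset S$ is an observable $F=\prod_ju(x_j)$ such that $Y$ is a union of at most $A$ unit balls, $u:S\to[0,1]$ is continuous, $u=1$ outside $Y$, and $\|\nabla u\|_{L^2}\le A$.

**Proposition 2.3.** *Let $0<\beta<2+\varepsilon_0$. There is $\delta>0$ such that the following holds for every smooth real $\psi$ with $|\nabla\psi|+|\nabla^2\psi|\le\delta$. We have $\rho_\psi\le C$. Moreover, for smooth complex $f,g$ and local factors $F,F'$ of size $A$ on $Y,Y'$:*

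*(i) if $\bar Df$ is supported in $B(y,1)$, then*
$$|\operatorname{Cov}_\psi(\nu(f),\nu(g))|\le C\|\bar Df\|_\infty\sup_xe^{-c|x-y|}|Dg(x)|;$$

*(ii) $|\operatorname{Cov}_\psi(F,\nu(g))|\le C_A\sup_xe^{-c\operatorname{dist}(x,Y)}|Dg(x)|$;*

*(iii) $|\operatorname{Cov}_\psi(F,F')|\le C_Ae^{-c\operatorname{dist}(Y,Y')}$.*

We call such $\psi$ *admissible*. In (i) only $\bar Df$ is localized, and $f$ itself may have a long tail.

It suffices to prove (i)–(iii) with an extra factor $1+\sup\rho_\psi$ on the right. Indeed, in the chart centred at $y$, $\rho_\psi$ equals $e^\psi w^{\beta(N-1)/2}$ times a mixture of the subharmonic functions $\prod_j|z-z_j|^\beta$. So $\rho_\psi(y)\le C\,\mathbb E_\psi\nu(\eta)$ for a bump function $\eta$ supported in $B(y,1)$. Differentiating $\mathbb E_{t\psi}\nu(\eta)$ in $t$ and using the weakened form of (i) gives
$$\sup\rho_{t\psi}\le C+C\int_0^t\sup\rho_{s\psi}\,ds .$$
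Grönwall's lemma then bounds $\rho_\psi$.

## 3 Fermionic cluster expansion

Throughout this section $\varepsilon=\beta-2>0$ is small.

### 3.1 Removing the long-range part

For bounded $a,\tilde a$ of weights $2$ and $-2$, put $\mathcal A=\begin{pmatrix}0&\tilde a\\a&0\end{pmatrix}$. With $J=(1-|x-x'|^2/N)^N$, define in a fixed chart
$$q_0(a)=\frac1{\pi^2}\,\mathrm{p.v.}\!\iint\frac{J}{(z-z')^2}\,(wa)(z)\,(wa)(z')\,d^2z\,d^2z',$$
$$q(\mathcal A)=\tfrac12q_0(a)+\tfrac12\overline{q_0(\bar{\tilde a})}+\operatorname{tr}(P\tilde aG^*Ga)+\frac1\pi\int a\tilde a .$$
If $\mathcal A,\mathcal A'$ are supported in cells at distance $d$, the associated symmetric bilinear form satisfies
$$|q(\mathcal A,\mathcal A')|\le Ce^{-cd^2}\|\mathcal A\|_\infty\|\mathcal A'\|_\infty .\tag{3.1}$$
For the trace term this follows from (2.4). The kernel of $q_0$ with respect to $dx\,dx'$ has modulus $J/|x-x'|^2$, which settles the case $d\ge1$. For $d<1$ we write $J=1+(J-1)$, and use $|J-1|\le|x-x'|^2$ and the $L^2$ boundedness of the Beurling transform.

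Let $K$ be the upper left block of $(1-\mathcal G\mathcal A)^{-1}\mathcal G$, and set
$$\Phi(\mathcal A;y_1,\dots,y_n)=e^{q(\mathcal A)}\det\nolimits_3(1-\mathcal G\mathcal A)\,\det[K(y_i,y_j)]_{i,j\le n}.\tag{3.2}$$
We show in Section 3.2 that $K$ has a continuous kernel and that $\Phi$ extends to an entire function of $\mathcal A$. The next lemma is a form of Quillen's anomaly formula [Q]. We use it in the spirit of Coleman's correspondence [Co].

**Lemma 3.1.** *Let $\varphi,\tilde\varphi$ be smooth complex functions of mean zero, and put $a=D\varphi$, $\tilde a=\bar D\tilde\varphi$. For every $n\ge0$ and every bounded symmetric function $W$ of $n$ points,*
$$e^{-\frac1{8\pi}\int(\nabla(\varphi-\tilde\varphi))^2}\,\mathbb E^{\rm Sl}\Big[e^{\nu(\varphi+\tilde\varphi)}\sum_{|I|=n}W(x_I)\Big]=\frac1{n!}\int W(y)\,\Phi(\mathcal A;y)\,dy .$$

*Proof.* Replace $\varphi,\tilde\varphi$ by $t\varphi,t\tilde\varphi$. By analyticity we may take $t$ small. Put $\psi=\varphi+\tilde\varphi$, $E=e^{t\psi}$ and $\Pi=P(PEP)^{-1}P$. By Wick's rule the expectation equals
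$$\det(PEP)\,\frac1{n!}\int W(y)\det[(\Pi E)(y_i,y_j)]\,dy ,$$
where the first determinant is taken on the range of $P$. We have the factorization
$$\mathcal D-t\mathcal A=\begin{pmatrix}e^{-t\tilde\varphi}&0\\0&e^{t\varphi}\end{pmatrix}\begin{pmatrix}E&D^*\\D&0\end{pmatrix}\begin{pmatrix}e^{-t\varphi}&0\\0&e^{t\tilde\varphi}\end{pmatrix}.$$
Using $DG=1$ and $GD=1-P$, one checks that its inverse $\mathcal G_t=(1-t\mathcal G\mathcal A)^{-1}\mathcal G$ is
$$\mathcal G_t=\begin{pmatrix}e^{t\varphi}&0\\0&e^{-t\tilde\varphi}\end{pmatrix}\begin{pmatrix}\Pi&(1-\Pi E)G\\G^*(1-E\Pi)&-G^*(E-E\Pi E)G\end{pmatrix}\begin{pmatrix}e^{t\tilde\varphi}&0\\0&e^{-t\varphi}\end{pmatrix}.$$
Hence $K=e^{t\varphi}\Pi e^{t\tilde\varphi}$, which has the same principal minors as $\Pi E$. It remains to identify $\det(PEP)$.

Let $[\,\cdot\,]_{\ge2}$ denote the part of order at least two in $t$. Then
$$\frac d{dt}\log\det\nolimits_3(1-t\mathcal G\mathcal A)=-\operatorname{tr}[\mathcal G_t\mathcal A]_{\ge2}.$$
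The first diagonal block of $\mathcal G_t\mathcal A$ is $e^{t\varphi}Ge^{-t\varphi}a-e^{t\varphi}\Pi EGe^{-t\varphi}a$. The operator $[e^{t\varphi}Ge^{-t\varphi}a]_{\ge2}$ is trace class, because it differs from a block of $[\mathcal G_t\mathcal A]_{\ge2}$ by an operator of finite rank. Its kernel is continuous and vanishes on the diagonal, so its trace is zero. Since $GaP=GD\varphi P=(1-P)\varphi P$, the finite rank term has trace
$$-\operatorname{tr}(\Pi EGaP)=-\operatorname{tr}(\Pi E\varphi)+\operatorname{tr}(P\varphi).$$
The second diagonal block gives the same expression with $\tilde\varphi$, because $P\tilde aG^*=P\tilde\varphi(1-P)$. As $\operatorname{tr}(\Pi E\psi)=\frac d{dt}\log\det(PEP)$ and $\operatorname{tr}P\psi=0$, we obtain
$$\log\det(PEP)=\frac{t^2}2\operatorname{Cov}^{\rm Sl}(\nu(\psi),\nu(\psi))+\log\det\nolimits_3(1-t\mathcal G\mathcal A).$$

Finally we check that
$$q(\mathcal A)=\frac12\operatorname{Cov}^{\rm Sl}(\nu(\psi),\nu(\psi))-\frac1{8\pi}\int(\nabla(\varphi-\tilde\varphi))^2 .$$
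The mixed terms agree because $\operatorname{tr}(P\tilde\varphi(1-P)\varphi)=\operatorname{tr}(P\tilde aG^*Ga)$. For the terms quadratic in $\varphi$ we may assume, by density in $H^1$ and after adding a constant, that $\varphi$ has compact support in the chart. Recall that $wa=\bar\partial\varphi$. The part of $q_0$ with $J$ replaced by $1$ is a Beurling transform and equals $-\frac1\pi\int\partial\varphi\,\bar\partial\varphi\,d^2z=-\frac1{4\pi}\int(\nabla\varphi)^2$. For the rest,
$$\bar\partial_{z'}\bar\partial_z\frac{J-1}{(z-z')^2}=\bar\partial_{z'}\frac{Jw}{(z'-z)(1+\bar zz'/N)}=\pi w^2\delta(z-z')-\pi^2w^2w'^2|P|^2 .$$
This is $\pi^2$ times the covariance kernel of $\nu$ under $\mathbb E^{\rm Sl}$, as required. The terms quadratic in $\tilde\varphi$ follow by conjugation. ∎

We now split the Jastrow factor. Fix a smooth positive definite function $\varrho(|x|)$ on $\mathbb R^3$, supported in the unit ball, with $0\le\varrho\le\varrho(0)=1$. Define
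$$v(x,y)=\int_{|x-y|}^\infty\varrho(t)\frac{dt}t,\qquad\Gamma(x,y)=\int_0^1\big(\varrho(t|x-y|)-1\big)\frac{dt}t+\text{const},$$
where the constant gives $\Gamma$ mean zero on $S$. Then $v+\Gamma=-\log|x-y|+\text{const}$ and $0\le v\le\log_+(1/|x-y|)$. The kernel $\Gamma$ is smooth and positive semidefinite, and its derivatives are bounded uniformly in $N$.

Let $\phi_1,\phi_2$ be independent real Gaussian fields with covariance $\Gamma$, and write $\mathbf E$ for their expectation. With $\tau=i\sqrt\varepsilon$,
$$\prod_{i<j}|x_i-x_j|^\varepsilon=\text{const}\cdot\prod_{i<j}e^{-\varepsilon v(x_i,x_j)}\;\mathbf E\,e^{\tau\nu(\phi_1)}.\tag{3.3}$$
The field $\alpha=\frac12D(\phi_1+i\phi_2)$ satisfies $\mathbf E\,\alpha(x)\alpha(y)=0$ and $\mathbf E\,\alpha(x)\bar\alpha(y)=\frac12D_x\bar D_y\Gamma$. By (2.2) the latter vanishes for $|x-y|\ge1$. So $\alpha$ has finite range of dependence, although $\phi_1$ does not.

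For a bounded function $\sigma$ define
$$W_n(y)=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\prod_{j\in I}(1+\sigma(y_j))\prod_{\substack{i<j\\ i,j\in I}}e^{-\varepsilon v(y_i,y_j)} .$$
For $\sigma=0$ these are the sums over graphs without isolated vertices that appear in [GGR, LS]. By Möbius inversion,
$$\sum_{I\subset\{1,\dots,N\}}W_{|I|}(x_I)=\prod_j(1+\sigma(x_j))\prod_{i<j}e^{-\varepsilon v(x_i,x_j)}.$$
For bounded $a_0,\tilde a_0$ set
$$\Xi(\sigma,a_0,\tilde a_0)=\sum_{n\ge0}\frac1{n!}\int W_n(y)\,\mathbf E\,\Phi(\mathcal A;y)\,dy,\qquad a=\tau\alpha+a_0,\quad\tilde a=\tau\bar\alpha+\tilde a_0.\tag{3.4}$$

Let $f,g$ be smooth with mean zero. We apply Lemma 3.1 to
$$\varphi=\tfrac\tau2(\phi_1+i\phi_2)+g,\qquad\tilde\varphi=\tfrac\tau2(\phi_1-i\phi_2)+f .$$
Then $\varphi+\tilde\varphi=\tau\phi_1+f+g$ and $\varphi-\tilde\varphi=-\sqrt\varepsilon\,\phi_2+g-f$. The $\phi_1$-integral is (3.3), and the $\phi_2$-integral is Gaussian and diagonal in spherical harmonics. The result is
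$$\mathbb E\Big[e^{\nu(f+g)}\prod_j(1+\sigma(x_j))\Big]=\text{const}\cdot e^{\mathcal Q(g-f)}\,\Xi(\sigma,Dg,\bar Df).\tag{3.5}$$
Here the constant is positive and independent of $f,g,\sigma$, and $\mathcal Q$ is the quadratic form of the symmetric bilinear form
$$\mathcal Q(f,g)=\frac1{2\pi}\int\bar Df\,\Big(1+\frac\varepsilon\pi D\Gamma D^*\Big)^{-1}Dg .$$

**Theorem 3.2.** *There are $\varepsilon_0,\delta_0>0$ such that, for $0<\varepsilon<\varepsilon_0$ and $\|\sigma\|_\infty,\|a_0\|_\infty,\|\tilde a_0\|_\infty\le\delta_0$,*
$$\Xi=\exp\sum_Z\mathcal E_Z,\qquad\sum_{Z\ni Q}e^{\operatorname{diam}Z}\sup|\mathcal E_Z|\le1\quad\text{for every cell }Q.$$
*Here $Z$ runs over sets of cells, $\mathcal E_Z$ is an analytic function of the restriction of $(\sigma,a_0,\tilde a_0)$ to $Z$, and the supremum is over all such data.*

We prove this in Sections 3.2 and 3.3. First we apply it.

*Proof of Proposition 2.3 for $\beta>2$.* Take $\delta=\delta_0$ and use (3.5) with $g$ replaced by $\psi+sg$ and $f$ replaced by $s'f$.

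For (i), differentiate the logarithm of (3.5) in $s$ and $s'$ at $0$. The kernel of $D\Gamma D^*$ is bounded and has range $1$, so the Neumann series gives the required bound for $\mathcal Q(f,g)$. The term $\mathcal E_Z$ contributes only if $Z$ meets $B(y,1)$. By Cauchy's estimate it then contributes at most $C\sup|\mathcal E_Z|\,\|\bar Df\|_\infty\sup_Z|Dg|$. Summing over $Z$ gives (i).

For (ii), we may assume by (2.3) that $Dg$ is supported in a unit ball at distance $d$ from $Y$. Since $u-1$ need not be small, we consider
$$F_\zeta=\prod_j\big(1+\zeta(u(x_j)-1)\big),\qquad|\zeta-1|\le1 .$$
Then $|F_\zeta|\le1$ and $F_1=F$. By the Cauchy–Schwarz inequality and (i) with $f=\bar g$, the polynomial $p(\zeta)=\operatorname{Cov}_\psi(F_\zeta,\nu(g))$ is bounded by $C\|Dg\|_\infty$ on this disc. If also $|\zeta|\le\delta_0$, then
$$p(\zeta)=\mathbb E_\psi F_\zeta\;\partial_s\big|_{s=0}\sum_Z\Big[\mathcal E_Z\big(\zeta(u-1),D\psi+sDg,0\big)-\mathcal E_Z\big(0,D\psi+sDg,0\big)\Big].$$
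Only sets $Z$ meeting both $Y$ and the support of $Dg$ contribute, so $|p(\zeta)|\le C_Ae^{-d}\|Dg\|_\infty$. This bound holds on a fixed arc of the circle $|\zeta-1|=1$. Since $\log|p|$ is subharmonic, $|p(1)|\le C_Ae^{-cd}\|Dg\|_\infty$. Summing over the balls, with a smaller $c$, gives (ii).

For (iii) we may assume $d=\operatorname{dist}(Y,Y')>0$. On the same arc, Theorem 3.2 gives $\mathbb E_\psi F_\zeta F'_\zeta=\mathbb E_\psi F_\zeta\,\mathbb E_\psi F'_\zeta\,\exp O_A(e^{-d})$. On the whole disc the covariance is at most $2$. We conclude as before. ∎

### 3.2 Bounds on the determinants

Let $X$ be a set of cells, which we identify with their union. Join two cells of $X$ if their distance is at most $9$, and call the connected components $X_1,\dots,X_k$ *clusters*. Let $d_{ij}=\operatorname{dist}(X_i,X_j)$, let $U_i$ be the open $4$-neighbourhood of $X_i$, and let $U=\bigcup_iU_i$. For complex $s_{ij}=s_{ji}$ with $s_{ii}=1$, and $\mathcal A$ supported in $X$, put
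$$\mathcal G_s=\sum_{i,j}s_{ij}1_{U_i}\mathcal G1_{U_j},\qquad q_s(\mathcal A)=\sum_{i,j}s_{ij}\,q(1_{X_i}\mathcal A,1_{X_j}\mathcal A).$$
For $y_1,\dots,y_n\in X$, define $\Phi_s$ by (3.2) with $\mathcal G_s$ and $q_s$ in place of $\mathcal G$ and $q$. If all $s_{ij}=1$, then $\Phi_s=\Phi$. Finally put
$$t_Q=1+\sup_Q(|a|+|\tilde a|),\qquad t(y)=1+\sup_{B(y,4)}(|a|+|\tilde a|),\qquad b(x,y)=\begin{cases}|x-y|/2,&|x-y|\le1,\\1,&|x-y|>1.\end{cases}$$
The next lemma plays the role of the Gram bound in [LS].

**Lemma 3.3.** *If $|s_{ij}|\le e^{4d_{ij}}$, then*
$$|\Phi_s(\mathcal A;y)|\le\exp\Big(C\sum_{Q\in X}t_Q^2+C\sum_{j=1}^nt(y_j)\Big)\prod_{i<j}b(y_i,y_j)^2 .$$

The usual bound on $\det_3$ would give $t_Q^3$ in the exponent, which is not integrable against a Gaussian. The improvement uses a splitting of the kind introduced by Seiler [Se] for the Yukawa model.

*Proof.* By (3.1), $|q_s|\le C\sum_Qt_Q^2$. By (2.4), the kernel of $\mathcal G_s$ is bounded by $Ce^{-|x-y|}/|x-y|$, so $\|\mathcal G_s\|\le C$. Write $M=\mathcal G_s\mathcal A$ and assume for now that $1-M$ is invertible.

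*Step 1: a determinant inequality.* Suppose that $M=M_1+M_2+M_3$ with $\|M_p\|_p<\infty$ and $\|M_3\|\le\frac12$, and put $V=M_1+M_2$. We claim that, for trace class $B$,
$$\log\big|\det\nolimits_3(1-M)\det(1+(1-M)^{-1}B)\big|\le C\Big(\sum_{p=1}^3\|M_p\|_p^p+\|B\|_1\Big)+\tfrac12|\operatorname{tr}V^2| .\tag{3.6}$$
By approximation we may take all operators of finite rank. With $R=(1-M_3)^{-1}=1+M_3+M_3^2R$, the product of determinants equals
$$\det\nolimits_3(1-M_3)\,\det\nolimits_2\big(1-R(V-B)\big)\exp\big(\operatorname{tr}RB-\operatorname{tr}M_3^2RV+\tfrac12\operatorname{tr}V^2\big).$$
The first factor has modulus at most $\exp(C\|M_3\|_3^3)$. Moreover
$$|\operatorname{tr}M_3^2RV|\le\|M_1\|_1+2\|M_3\|_4^2\|M_2\|_2,\qquad\|M_3\|_4^4\le\|M_3\|_3^3 .$$
For the second factor we use the convex increasing function $\Omega(t)=t^2/(1+t)$. It satisfies $\log|(1+\lambda)e^{-\lambda}|\le4\Omega(|\lambda|)$ and $\Omega(s+t)\le s+t^2$. Weyl's inequality and the singular value bound $\mu_{2n-1}(T_1+T_2)\le\mu_n(T_1)+\mu_n(T_2)$ therefore give
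$$\log|\det\nolimits_2(1+T_1+T_2)|\le8\big(\|T_1\|_1+\|T_2\|_2^2\big).$$
This proves (3.6).

*Step 2: splitting $M$.* For $Q\in X$ use the chart centred at $x_Q$, and identify $L^2(dx)$ with $L^2(d^2z)$ through multiplication by $w$. Let $\mathcal C$ be convolution with $1/(\pi z)$. By the formula for $G$ and (2.4), the block $1_QM1_Q$ equals
$$1_Q\operatorname{diag}(\mathcal C\,wa,\ \mathcal C^*w\tilde a)1_Q\tag{3.7}$$
up to a kernel bounded by $Ct_Q(1+|\log|z-z'||)$.

Let $r=1/(4t_Q)$ and let $\mathcal C_r$ be convolution with $(1-e^{-|z|^2/r^2})/(\pi z)$. Define $M_1$ and $M_3$ as the direct sums over $Q$ of (3.7), with $\mathcal C$ replaced by $\mathcal C_r$ and by $\mathcal C-\mathcal C_r$ respectively. Let $M_2=M-M_1-M_3$.

Young's inequality gives $\|\mathcal C-\mathcal C_r\|\le\sqrt\pi\,r$, so $\|M_3\|\le\frac12$. The Fourier multiplier of $\mathcal C_r$ has modulus $2|k|^{-1}e^{-r^2|k|^2/4}$, whose integral is $C/r$. The multiplier of $\mathcal C-\mathcal C_r$ has modulus $2|k|^{-1}(1-e^{-r^2|k|^2/4})$, whose cube has integral $Cr$. Using the Kato–Seiler–Simon inequality [Si, Theorem 4.1] for the latter, we get
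$$\|M_1\|_1+\|M_3\|_3^3\le C\sum_Q\big(t_Q/r+t_Q^3r\big)\le C\sum_Qt_Q^2 .$$
Also $\|M_2\|_2^2\le C\sum_Qt_Q^2$, because $\int_Q\int_{S\setminus Q}e^{-|x-y|}|x-y|^{-2}\le C$.

It remains to bound $\operatorname{tr}V^2$. Only diagonal blocks enter $\operatorname{tr}M_1M_2$, and the kernel bounds above give $|\operatorname{tr}M_1M_2|\le C\sum_Qt_Q^2$. The trace of $M_1^2$ is a sum of quadratic forms in $1_Qwa$ and $1_Qw\tilde a$, with kernel $-(1-e^{-|z|^2/r^2})^2/(\pi z)^2$ or its conjugate. This kernel is an average of truncated Beurling kernels, which are uniformly bounded on $L^2$. So the right side of (3.6) is at most $C\sum_Qt_Q^2+C\|B\|_1$.

*Step 3: the minors.* On $U$ we have $\mathcal D\mathcal G_s=1$. Hence the range of $K$ lies in $\mathcal B=\{f\in L^2(U):Df=af\}$. Likewise, the range of $K^*$ lies in the space $\tilde{\mathcal B}$ defined with $\bar{\tilde a}$ in place of $a$.

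Let $f\in\mathcal B$ and $y\in X$. In the chart centred at $y$ put $\theta=\mathcal C(wa1_{|z|<4})$, so that $|\theta|\le Ct(y)$. By (2.1), the function $e^{-\theta}w^{-(N-1)/2}f$ is holomorphic for $|z|<4$. Its mean value property shows that $f(y)=\langle e_y,f\rangle$ for some $e_y\in\mathcal B$. We define $\tilde e_y\in\tilde{\mathcal B}$ in the same way. Then $K$ has the continuous kernel $K(y,y')=\langle e_y,K\tilde e_{y'}\rangle$.

If $f$ vanishes at the distinct points $y_1,\dots,y_{j-1}$, then Jensen's formula on the circles $3<|z|<4$ around $y_j$ gives
$$|f(y_j)|\le e^{Ct(y_j)}\,\|f\|_{L^2}\prod_{i<j}b(y_i,y_j).$$
This bounds the distance from $e_{y_j}$ to the span of the preceding vectors, and similarly for $\tilde e_{y_j}$. The Gram–Schmidt procedure therefore yields orthonormal families $f_i$ and $\tilde f_j$ with
$$|\det[K(y_i,y_j)]|\le\big|\det[\langle f_i,K\tilde f_j\rangle]\big|\prod_je^{Ct(y_j)}\prod_{i<j}b(y_i,y_j)^2 .$$
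Put $B=\sum_j|\mathcal G_s\tilde f_j\rangle\langle f_j|$, so that $\|B\|_1\le Cn$. The determinant on the right is the coefficient of $\zeta^n$ in $\det(1+\zeta(1-M)^{-1}B)$. Cauchy's estimate on $|\zeta|=1$, together with Steps 1 and 2, gives the asserted bound.

The mean value formulas also show that $K(y,y')$ is analytic in $(\mathcal A,s)$ wherever $\det_3(1-M)\ne0$. The bound just proved holds on any bounded set of $s$, with other constants. By Riemann's removable singularity theorem, $\Phi_s$ extends to an entire function of $s$ and of any finite-dimensional family of fields $\mathcal A$, and the bound persists. ∎

### 3.3 Absolute convergence

*Proof of Theorem 3.2.* Attach a complex variable $\lambda_Q$ to each cell, and put $\lambda(x)=\lambda_Q$ for $x\in Q$. In (3.4) make the replacements
$$\sigma\to\lambda\sigma,\qquad v(x,y)\to\lambda(x)\lambda(y)v(x,y),\qquad\mathcal A\to\lambda\mathcal A .$$
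Then $W_n(y)=0$ whenever some $\lambda(y_j)=0$. So if $\lambda$ is supported in $X$, all points $y_j$ lie in $X$, and we may replace $\Phi$ by $\Phi_s$. Call the resulting function $\Xi^X(\lambda,s)$.

*A bound on polydiscs.* Let $\Lambda>1$ and suppose that $\Lambda\delta_0\le1$ and $\Lambda^2\varepsilon\le c$. We claim that, with $C$ independent of $\Lambda$,
$$|\Xi^X(\lambda,s)|\le C^{|X|}\qquad\text{for }|\lambda_Q|\le\Lambda,\quad|s_{ij}|\le e^{4d_{ij}},\tag{3.8}$$
where $|X|$ is the number of cells. Since $e^v\le1/b$, we have $|W_n|\le3^n\prod_{i<j}b(y_i,y_j)^{-1}$. This uses one of the two powers of $b$ in Lemma 3.3. If $n_Q$ points lie in $Q$, the other power gives a factor $\prod_Q2^{-n_Q(n_Q-1)/2}$. Completing the square in $n_Q$ shows that this factor absorbs $\exp(C\sum_jt(y_j))$ at the cost of $\exp(C\sum_Qt_Q^2)$. Summing over $n$ we find
$$|\Xi^X|\le C^{|X|}\,\mathbf E\exp\Big(C\Lambda^2\varepsilon\sum_{Q\in X}\sup_Q|\alpha|^2\Big).$$
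The Sobolev inequality and Fernique's theorem give $\mathbf E\exp(c\sup_Q|\alpha|^2)\le2$, uniformly in $Q$ and $N$. Split the cells into boundedly many classes, within each of which the distances exceed $1$. Hölder's inequality and independence then prove (3.8).

*Linked clusters.* We expand $\Xi$ in powers of $\lambda$ and sort the monomials by the set $X$ of variables that occur. Thus $\Xi$ is the sum, over $X$, of the Taylor coefficients of those monomials of $\Xi^X(\lambda,s)$ that contain every $\lambda_Q$ with $Q\in X$. The variables $s_{ij}$ in a monomial define a graph on the clusters of $X$. Let $\varpi(X)$ be the sum of the coefficients for which this graph is connected.

Suppose the clusters are divided into groups and $s_{ij}=0$ between different groups. Then $\Xi^X$ is a product over the groups. Indeed, $\mathcal G_s$ is block diagonal, $q_s$ is additive, $W_n$ is multiplicative, and the restrictions of $\alpha$ are independent. It follows that
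$$\Xi=\sum_{\mathcal X}\prod_{X\in\mathcal X}\varpi(X),\tag{3.9}$$
where $\mathcal X$ runs over families of non-empty sets of cells at mutual distance greater than $9$.

Let $\mathcal T(X)$ be the least total length of a tree on the cells of $X$, where the length of an edge is the distance between its two cells. A connected graph on the clusters has length at least $\mathcal T(X)-9|X|$. By (3.8) and Cauchy's estimate,
$$|\varpi(X)|\le\Big(\frac C{\Lambda-1}\Big)^{|X|}e^{-2\mathcal T(X)}\prod_{i<j}\big(1-e^{-2d_{ij}}\big)^{-1}\le\Big(\frac{C'}{\Lambda-1}\Big)^{|X|}e^{-2\mathcal T(X)}.$$
Let $\bar\varpi(X)$ be the right side multiplied by $e^{\operatorname{diam}X+9}$. Since $\operatorname{diam}X\le\mathcal T(X)+|X|$, Cayley's formula gives
$$\sum_{X\ni Q}\bar\varpi(X)e^{|X|}\le\sum_{n\ge1}\frac{n^{n-2}}{(n-1)!}\Big(\frac C{\Lambda-1}\Big)^n .\tag{3.10}$$
This tends to zero as $\Lambda\to\infty$. We fix $\Lambda$ large, and then $\delta_0$ and $\varepsilon_0$.

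*The logarithm.* We use the Kotecký–Preiss criterion in the form of [FV, Theorem 5.4]. Its hypothesis is
$$\sum_{X':\,\operatorname{dist}(X,X')\le9}\bar\varpi(X')e^{|X'|}\le|X|\quad\text{for all }X,$$
which holds by (3.10). Its conclusion is that (3.9) is the exponential of $\sum_m\sum_{X_1,\dots,X_m}\varphi_m(X_1,\dots,X_m)\prod_i\varpi(X_i)$, and that for every $X_1$
$$\sum_{m\ge1}m\sum_{X_2,\dots,X_m}|\varphi_m(X_1,\dots,X_m)|\prod_{i\ge2}\bar\varpi(X_i)\le e^{|X_1|}.$$
The Ursell function $\varphi_m$ vanishes unless the sets $X_i$ are connected through distances at most $9$. In that case $\operatorname{diam}\bigcup_iX_i\le\sum_i(\operatorname{diam}X_i+9)$. Collecting the terms with $\bigcup_iX_i=Z$ into $\mathcal E_Z$, and using (3.10) once more, proves the theorem. ∎

## 4 Moments of the characteristic polynomial

This section uses only Proposition 2.3. Fix a smooth $\chi\ge0$ on $[0,\infty)$, supported in $[0,1)$, with $\pi\int\chi=1$. For $1\le r\le\sqrt N/2$ define
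$$\chi_r(y,x)=r^{-2}\chi(|x-y|^2/r^2),\qquad L_{y,r}=\int\chi_r(y,x)L(x,\cdot)\,dx,\qquad h_{N,r}(y)=-\nu(L_{y,r}).$$
For $g$ of mean zero we have $\frac1{2\pi}\int\nabla L_{y,r}\cdot\nabla g=\int\chi_r(y,\cdot)\,g$. In particular
$$\frac1{2\pi}\int\nabla L_{y,r}\cdot\nabla L_{y',r'}=\iint\chi_r(y,x)\chi_{r'}(y',x')L(x,x')=\log\frac{\sqrt N}{\max(r,r',|y-y'|)}+O(1).\tag{4.1}$$
Averaging over circles in the chart centred at $y$ shows that $L_{y,r}-L(y,\cdot)=\log u_{y,r}+\text{const}$, where
$$\log u_{y,r}(z)=-\int\chi_r(y,x')\log_+\frac{|z'|}{|z|}\,dx' .$$
Thus, for $\gamma\ge0$,
$$e^{\gamma h_N(y)}=e^{\gamma b_r}\,e^{\gamma h_{N,r}(y)}\,F_{y,r},\qquad F_{y,r}=\prod_ju_{y,r}(x_j)^\gamma,\qquad b_r=-\frac1\pi\int\log u_{y,r}.\tag{4.2}$$
For fixed $r$ and $\gamma$, $F_{y,r}$ is a local factor of bounded size. As $N\to\infty$, $b_r$ converges and $u_{y,r}$ converges uniformly in the chart. Jensen's inequality and $\rho_\psi\le C$ give
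$$\mathbb E_\psi F_{y,r}\ge c\qquad\text{for all admissible }\psi.\tag{4.3}$$

### 4.1 Smeared charges

Fix a large constant $A$. A *profile* is a sum $\omega(x)=\sum_k(r_k+|x-y_k|)^{-1}$ of at most $A$ terms with $1\le r_k\le\sqrt N$. It satisfies
$$\omega(x)\le(1+|x-x'|)\,\omega(x'),\qquad\tfrac12N^{-1/2}\le\omega\le A,\qquad\|\omega\|_{L^3}\le C\sum_kr_k^{-1/3}.$$
For smooth real $f$ we write $f\prec\omega$ if $|\nabla f|\le A\omega$ and $|\nabla^2f|\le A\omega^2$. For example, $L_{y,r}\prec(r+|\cdot-y|)^{-1}$. A fixed smooth function on $\mathbb S^2$ satisfies the same bound with $r=\sqrt N$.

**Lemma 4.1.** *Let $f\prec\omega_1$, $g\prec\omega_2$ and $\psi\prec\omega_3$, with $\psi$ admissible. Then*
$$\Big|\operatorname{Cov}_\psi(\nu(f),\nu(g))-\frac1{2\pi\beta}\int\nabla f\cdot\nabla g\Big|\le C\|\omega_1\omega_2\|_{L^{3/2}} .$$

*Proof.* Write $B_\psi(f,g)$ for the covariance. Let $p$ be the restriction to $S$ of a linear function on $\mathbb R^3$, and let $V$ be the complex vector field $Vf=4\,Dp\,\bar Df$. Its real part is $\nabla p$ and its imaginary part generates rotations. Hence
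$$\operatorname{div}V=-\frac8Np,\qquad(V_x+V_y)\log|x-y|=-\frac2N\big(p(x)+p(y)\big).$$
Integration by parts in all particles gives, for every smooth $k$, the Ward identity
$$2\beta_NB_\psi(k,p)=\mathbb E_\psi\nu(Vk)+B_\psi(k,V\psi),\qquad\beta_N=\beta+\frac{4-\beta}N.\tag{4.4}$$

We take $k=f_Q$ from (2.3), and choose $p$ with $p(x_Q)=0$ and $\nabla p(x_Q)=\nabla g(x_Q)$. In the following, profiles are evaluated at $x_Q$. We have
$$|\nabla p|\le C\omega_2,\qquad|\nabla^2p|\le C\omega_2^2,\qquad|\nabla(g-p)(x)|\le C(1+|x-x_Q|)^3\omega_2^2 .$$
Proposition 2.3(i) therefore gives
$$|B_\psi(f_Q,g-p)|\le C\omega_1\omega_2^2,\qquad|B_\psi(f_Q,V\psi)|\le C\omega_1\omega_2\omega_3 .$$
The function $Vf_Q=4\eta_Q\,Dp\,\bar Df$ is supported in $B(x_Q,1)$ and has gradient $O(\omega_1\omega_2)$. Using (i) again,
$$\mathbb E_\psi\nu(Vf_Q)=\frac1\pi\int Vf_Q+\int_0^1B_{t\psi}(Vf_Q,\psi)\,dt=\frac4\pi\int\eta_Q\,\bar Df\,Dg+O\big(\omega_1\omega_2(\omega_2+\omega_3)\big).$$
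Replacing $\beta_N$ by $\beta$ in (4.4) costs $O(\omega_1\omega_2/N)$. Summing over $Q$ bounds the total error by $C\int\omega_1\omega_2(\omega_2+\omega_3)$, and Hölder's inequality finishes the proof. ∎

For $\psi$ of mean zero put
$$\mathcal R(\psi)=\log\mathbb Ee^{\nu(\psi)}-\frac1{4\pi\beta}\int|\nabla\psi|^2 .$$
This functional and its first derivative vanish at $0$, and Lemma 4.1 bounds its second derivative. So if $\psi_i\prec\omega_i$ and $s\psi_1+t\psi_2$ is admissible for all $s,t\in[0,1]$, then
$$|\mathcal R(\psi_1)|\le C\|\omega_1\|_{L^3}^2,\qquad|\mathcal R(\psi_1+\psi_2)-\mathcal R(\psi_1)-\mathcal R(\psi_2)|\le C\|\omega_1\omega_2\|_{L^{3/2}}.\tag{4.5}$$
The last norm is at most $\|\omega_1\|_{L^3}\|\omega_2\|_{L^3}$. It is also at most $Cd^{-1/3}$ if the centres of $\omega_1$ are at distance at least $d$ from those of $\omega_2$.

### 4.2 Point charges (proof of Theorem 1.1)

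We first show that expectations of local factors converge.

**Lemma 4.2.** *Let $u:\mathbb C\to[0,1]$ be continuous, with $u-1\in H^1$ of compact support. Let $F=\prod_ju(z_j)$ in the chart centred at $o$. Then $\mathbb EF$ converges as $N\to\infty$.*

*Proof.* We indicate the particle number by an index and show that $\mathbb E^{N+1}F-\mathbb E^NF=O(N^{-2})$.

Apply Proposition 2.3(ii) to the gas of $N+1$ particles, with $g$ a normalized bump of radius $1/N$ at the antipode of $o$. Up to $O(e^{-c\sqrt N})$, this shows that $\mathbb E^{N+1}F$ is an average of expectations of $F$ conditioned on a particle at a point $y$ with $|z_y|\ge cN^2$.

Identify the two spheres through their charts. The other $N$ particles then have the law (1.1) reweighted by $e^{\nu(\varphi)}$, where, with distances taken on the $N$-particle sphere,
$$\varphi(x)=\beta\log|x-y|+f_N(x),\qquad f_N=\Big(\frac{\beta N}2+2\Big)\log\frac{w_{N+1}}{w_N}=-\Big(\frac{\beta N}2+2\Big)\log\Big(1-\frac{|x-o|^2}{N(N+1)}\Big).$$
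For a large fixed $r$, the function $\psi=f_N-\beta L_{y,r}$ is admissible. By (4.2) with $\gamma=\beta$, the conditional expectation is $\mathbb E_\psi FF_{y,r}/\mathbb E_\psi F_{y,r}$. By (iii) and (4.3), it equals $\mathbb E_\psi F+O(e^{-c\sqrt N})$.

Up to a constant, $\log|x-y|=\frac12\log(1-|x-o|^2/N)+\log|1-z/z_y|$. The terms of order $1/N$ in $\varphi$ therefore cancel, and
$$|\nabla\psi(x)|\le C(1+|x-o|)^3N^{-2}\qquad\text{for }|x-o|\le\sqrt N/2 .$$
Applying (ii) along the path $t\psi$ gives $\mathbb E_\psi F=\mathbb E^NF+O(N^{-2})$. ∎

*Proof of Theorem 1.1.* Put $\psi_k=-\gamma_kL_{y_k,r}$ and $\psi=f+\sum_k\psi_k$. We fix $r$ so large that all the tilts below are admissible for large $N$. Let $F_k$ be the local factor in (4.2) for $y_k$ and $\gamma_k$. The expectation in the theorem equals
$$\exp\Big(\sum_k\gamma_kb_r+\frac1{4\pi\beta}\int|\nabla\psi|^2+\mathcal R(\psi)\Big)\;\mathbb E_\psi\prod_kF_k .\tag{4.6}$$
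On $S$ the points $y_k$ are at distances of order $\sqrt N$. So (4.5) gives $\mathcal R(\psi)=\sum_k\mathcal R(\psi_k)+o(1)$. Using (iii), and then (ii) along the segment from $\psi$ to $\psi_k$, we get
$$\mathbb E_\psi\prod_kF_k=\prod_k\mathbb E_\psi F_k+o(1)=\prod_k\mathbb E_{\psi_k}F_k+o(1).$$
By (4.3) these errors are also relative errors. Hence (4.6) equals $(1+o(1))\prod_k\mathbb Ee^{\gamma_kh_N(y_k)}$ times the exponential of
$$\frac1{4\pi\beta}\int\Big(|\nabla\psi|^2-\sum_k|\nabla\psi_k|^2\Big).$$
By (4.1) and the identity preceding it, this converges to the exponent in the theorem.

It remains to treat a single charge with $f=0$. Put $c_N=N^{-\gamma^2/(4\beta)}\mathbb Ee^{\gamma h_N(y)}$. By (4.1), (4.3), (4.5) and (4.6), $c_N$ is bounded above and away from zero.

Let $r'>r$ be fixed, and compare $\psi=-\gamma L_{y,r}$ with $\psi'=\psi+\gamma L_{y,r'}$. Uniformly in $N$, (4.5) gives $\mathcal R(\psi)-\mathcal R(\psi')=O(r'^{-1/3})$, and (ii) gives $\mathbb E_\psi F_{y,r}-\mathbb E_{\psi'}F_{y,r}=O(1/r')$. By (4.2) we also have $e^{\gamma b_r}e^{\nu(\psi')}F_{y,r}=e^{\gamma b_{r'}}F_{y,r'}$. Therefore
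$$c_N=\big(1+O(r'^{-1/3})\big)\Big[N^{-\gamma^2/(4\beta)}\exp\Big(\frac1{4\pi\beta}\int\big(|\nabla\psi|^2-|\nabla\psi'|^2\big)+\gamma b_{r'}\Big)\Big]\,\mathbb EF_{y,r'} .$$
As $N\to\infty$, the bracket converges by the first equality in (4.1). The last factor converges by Lemma 4.2, since replacing $u_{y,r'}$ by its uniform limit changes it by $o(1)$. Letting $r'\to\infty$ shows that $c_N$ converges, and we define $c_\beta(\gamma)$ as its limit. ∎

### 4.3 Multiplicative chaos (proof of Theorem 1.3)

We return to the unit sphere. Put $\kappa=\gamma/\sqrt\beta<2$ and $X_k=\sqrt\beta\,h_{N,r_k}$, where $r_k=e^{-k}\sqrt N$ and $1\le k\le n$. Here $n$ is the largest integer with $r_n\ge r$, for a large fixed $r$. On $\mathbb S^2$, the mollifier defining $X_k$ does not depend on $N$.

By (4.1) and (4.5), for sums of at most three terms with $|\theta_i|\le2$,
$$\log\mathbb E\exp\sum_i\theta_iX_{k_i}(y_i)=\frac12\sum_{i,j}\theta_i\theta_j\min\Big(k_i,\,k_j,\,\log\frac2{|y_i-y_j|}\Big)+O(1).\tag{4.7}$$
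Define $m_l=e^{\kappa X_l}/\mathbb Ee^{\kappa X_l}$ and $m_*=e^{\gamma h_N}/\mathbb Ee^{\gamma h_N}$. By (4.2) and (4.3), $m_*\le Cm_n$.

Choose $\kappa'\in(\kappa,2\kappa)$ such that $s=\kappa^2-\frac12(2\kappa-\kappa')^2<2$. Let $k\le l\le n$ and $l'\le n$, and put $j=\min\big(l,l',\lfloor\log(2/|x-y|)\rfloor\big)$. By (4.7), $\mathbb E\,m_l(x)m_{l'}(y)\le Ce^{\kappa^2j}$. The exponential Markov inequality with parameter $\kappa'-\kappa$ gives
$$\mathbb E\big[m_l(x)1_{X_k(x)>\kappa'k}\big]\le Ce^{-ck},\qquad\mathbb E\big[m_l(x)m_{l'}(y)1_{X_k(x)>\kappa'k}\big]\le Ce^{Cj-ck}.\tag{4.8}$$
With parameter $\kappa'-2\kappa$ it gives, for $j\ge1$,
$$\mathbb E\big[m_l(x)m_{l'}(y)1_{X_j(x)\le\kappa'j}\big]\le Ce^{sj}\le C|x-y|^{-s}.\tag{4.9}$$

Fix $k_0$. Let $\hat m_l(x)$ be $m_l(x)$ times the indicator that $X_k(x)\le\kappa'k$ for all $k_0\le k\le l$. Define $\hat m_*$ in the same way, with $k_0\le k\le n$. By (4.8) these truncations cost at most $Ce^{-ck_0}$ in $L^1$. We claim that, for every continuous real $\phi$,
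$$\lim_{l\to\infty}\limsup_{N\to\infty}\mathbb E\Big(\int\phi\,(\hat m_*-\hat m_l)\Big)^2=0.\tag{4.10}$$

Expand the square into three double integrals. For small $\eta$, the pairs with $|x-y|<\eta$ contribute $O(\eta^{2-s})$ by (4.9). For the other pairs, (4.8) allows us to drop all constraints with $k>k_1$, at a cost $C_\eta e^{-ck_1}$. The remaining constraints involve only the finite vector
$$\big(X_k(x),X_k(y)\big)_{k_0\le k\le k_1}.$$

Consider the distribution of this vector weighted by $m_*(x)m_*(y)$, by $m_*(x)m_l(y)$, or by $m_l(x)m_l(y)$. Theorem 1.1 gives the limit of its Laplace transform, so in each case it converges to a multiple of a Gaussian law. The three covariances are equal. The three masses and the three means differ only in that point values at $x$ or $y$ are replaced by mollified values, so they have common limits as $l\to\infty$. Each coordinate has positive variance, so the boundary of the constraint set has measure zero. By dominated convergence in $(x,y)$, the three integrals cancel in the limit. Letting $k_1\to\infty$ and then $\eta\to0$ proves (4.10).

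Letting $k_0\to\infty$, we conclude that
$$\lim_{l\to\infty}\limsup_{N\to\infty}\mathbb E\Big|\int\phi\,(m_*-m_l)\Big|=0 .$$
For fixed $l$, Theorem 1.1 shows that the finite-dimensional distributions and the second moments of $m_l$ converge to those of the mollified Gaussian density in Definition 1.2. Approximation by Riemann sums in $L^2$ gives convergence in law of $\int\phi\,m_l$. Sending $l\to\infty$, we find that $\int\phi\,m_*$ converges in law to $\int\phi\,d\mu^\kappa$ for every continuous $\phi$. This is equivalent to the asserted convergence of random measures. ∎

## 5 Higher temperatures

It remains to prove Proposition 2.3 for $0<\beta\le2$. Exponential decay of correlations in this range is due to [BL]. We need a version on the sphere that is uniform in $\psi$ and involves only the $\bar\partial$-derivatives of the observables, so we give a proof. It combines Hörmander's $L^2$ identity [Hö], the Helffer–Sjöstrand formula [HS] and Combes–Thomas weights [CT]. For a related spectral gap at $\beta=2$, see [Su].

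**Lemma 5.1.** *Let $0<\beta\le2$ and $|\Delta\psi|\le\beta/4$. Let $\theta:S\to\mathbb R$ have Lipschitz constant at most $\sqrt\beta/2$. For symmetric $F,F'\in H^1(S^N)$,*
$$|\operatorname{Cov}_\psi(\bar F,F')|\le\frac4\beta\Big(\mathbb E_\psi\sum_je^{-2\theta(x_j)}|D_jF|^2\Big)^{1/2}\Big(\mathbb E_\psi\sum_je^{2\theta(x_j)}|D_jF'|^2\Big)^{1/2}.$$

*Proof.* We may take $F,F'$ smooth. We first regularize the Jastrow factor. Let $\vartheta$ be smooth and convex, with $\vartheta(t)=t$ for $t\ge-1$ and $\vartheta$ constant for $t\le-2$. Put
$$\mathcal V=(2-\beta)\sum_{i<j}T\,\vartheta\big(T^{-1}\log|x_i-x_j|\big)-\nu(\psi).$$
At fixed $N$, the normalized density $|\Psi|^2e^{-\mathcal V}$ converges boundedly to that of $\mathbb E_\psi$ as $T\to\infty$. So it suffices to prove the inequality for this density with $T$ large. Scalar products below carry the weight $e^{-\mathcal V}$, and $\Psi$ is normalized.

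By (2.2) and $0\le\vartheta'\le1$, $\vartheta''\ge0$, the Hermitian matrix $H_{ij}=D_i\bar D_j\mathcal V$ satisfies
$$H\ge-\frac{2-\beta}2-\frac\beta{16},\qquad|H_{ij}|\le\frac C{T|x_i-x_j|^2}\quad(i\ne j).\tag{5.1}$$
This is the only place where $\beta\le2$ is used.

The adjoint of $D_j$ is $D_j^\dagger=-\bar D_j+\bar D_j\mathcal V$. The operator $\sum_jD_j^\dagger D_j$ is elliptic on antisymmetric functions of weight $N-1$ in each variable, and its kernel there is spanned by $\Psi$. So there is a smooth $\Theta$ with
$$\sum_jD_j^\dagger D_j\Theta=\big(F'-\langle\Psi,F'\Psi\rangle\big)\Psi .$$
With $\omega_i=D_i\Theta$, the covariance equals $\sum_i\langle(D_iF)\Psi,\omega_i\rangle$. Applying $D_i$ to the equation and using (2.1) gives
$$\sum_jD_j^\dagger D_j\omega_i+\frac{N+1}N\omega_i+\sum_jH_{ij}\omega_j=(D_iF')\Psi .$$

Write $\theta_i=\theta(x_i)$ and $\Sigma=\sum_i\|e^{\theta_i}\omega_i\|^2$. We pair this equation with $e^{2\theta_i}\omega_i$, sum over $i$ and take real parts. The first term contributes at least $-\|D\theta\|_\infty^2\Sigma\ge-\frac\beta{16}\Sigma$. The third term gives the quadratic form of the matrix $\cosh(\theta_i-\theta_j)H_{ij}$ in the vector $(e^{\theta_i}\omega_i)_i$. By (5.1), this matrix differs from $H$ by at most $C_N/T$ in norm, which is less than $\beta/8$ for large $T$. Altogether,
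$$\frac\beta4\Sigma\le\Sigma^{1/2}\Big(\sum_i\|e^{\theta_i}(D_iF')\Psi\|^2\Big)^{1/2}.$$
The Cauchy–Schwarz inequality in the formula for the covariance finishes the proof. ∎

*Proof of Proposition 2.3 for $\beta\le2$.* For (i), apply Lemma 5.1 with $F=\nu(\bar f)$, $F'=\nu(g)$ and $\theta=-\frac12\sqrt\beta\,|\cdot-y|$. For (ii) and (iii), take $\theta=-\frac12\sqrt\beta\operatorname{dist}(\cdot,Y)$ and note that a local factor satisfies $|D_jF|\le|\nabla u(x_j)|$. In each case we obtain the required bound with an extra factor $\sup\rho_\psi$. By the argument in Section 2.2, this is sufficient. ∎
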